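# Particle complexes and finite quotients of free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be any normal subgroup of a finitely generated free group $F$. We prove that $F/[N,N]$ is a limit of subgroups of virtually special groups, so it is locally embeddable into finite groups and hence sofic. No assumption is made on $F/N$, which may itself be non-sofic. The proof uses the canonical completion to build finite covers of a cube complex of particle configurations in $F/N$. As an application, every countable group of cohomological dimension at most two with vanishing second $\ell^2$-Betti number is hyperlinear.

## 1 Introduction

The canonical completion of Haglund and Wise [HW08] turns the geometry of special cube complexes into a supply of finite quotients, and much of the subsequent theory asks which relations can be imposed in these quotients. Wise's omnipotence theorem prescribes the orders of independent elements of a free group, up to a common factor [Wis00]. His Malnormal Special Quotient Theorem imposes relations inside almost malnormal quasiconvex subgroups [Wis21]. Shepherd recast the canonical completion in terms of imitators, and used this to prescribe the orders of independent convex elements without assuming hyperbolicity [She21].

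In each of these results the relations are kept apart by an independence hypothesis. Some restriction is unavoidable, since there are finitely presented groups that are not even sofic. The first non-sofic group was found by OpenAI; see [ST26] for the history and for a hyperbolic example. We show that every obstruction disappears if the relators are asked to commute instead of to vanish, however they overlap. To state this we recall a notion of Vershik and Gordon [VG97].

**Definition 1.1** (LEF groups). Let $F$ be a finitely generated free group. A quotient $F/K$ is *locally embeddable into finite groups*, or *LEF*, if for each $R$ some homomorphism from $F$ to a finite group kills exactly those words of length at most $R$ that lie in $K$. An arbitrary group is LEF if its finitely generated subgroups are.

This does not depend on the presentation. LEF groups are sofic, and sofic groups are hyperlinear [Pes08]. Our main theorem is proved in Section 4.2.

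**Theorem 1.2** (Abelianised extensions). *Let $F$ be a finitely generated free group and let $N\triangleleft F$. For every $R\geq1$ there is a virtually special cubulated group $G$ and a homomorphism $\psi:F\to G$ such that:*

1. *$\ker\psi<[N,N]$.*
2. *$\ker\psi$ contains every element of $[N,N]$ of length at most $R$.*

*In particular, $F/[N,N]$ is LEF.*

The closest earlier results transfer a property from $F/N$ to $F/[N,N]$ through a wreath product. Baumslag did this for residual finiteness [Bau63], and Hayes and Sale did it for soficity [HS18]. Dunwoody proved the converse of Baumslag's theorem [Dun65], so LEF cannot be improved to residually finite in Theorem 1.2. For soficity the converse fails, as we see by taking $F/N$ to be the group of Sandhu and Thom [ST26].

**Corollary 1.3.** *There is a finitely generated torsion-free LEF group with a free abelian normal subgroup whose quotient is a non-sofic hyperbolic group.*

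The commutator subgroup can be replaced by many other verbal subgroups. For a variety $\mathfrak U$ and a group $H$, write $\mathfrak U(H)$ for the smallest normal subgroup of $H$ with quotient in $\mathfrak U$.

**Theorem 1.4.** *Let $\mathfrak U$ be a variety that contains all abelian groups and whose relatively free groups are LEF. Then $F/\mathfrak U(N)$ is LEF for every normal subgroup $N$ of a finitely generated free group $F$. For example, $F/\gamma_k(N)$ is LEF for all $k\geq2$.*

Sometimes one can descend from $F/[N,N]$ to $F/N$. The extension need not split, but in Section 5 we show that a homological hypothesis makes it split approximately inside its von Neumann algebra.

**Theorem 1.5.** *Let $Q$ be a countable group of cohomological dimension at most two with $b_2^{(2)}(Q)=0$. Then $Q$ is hyperlinear; equivalently, its von Neumann algebra is Connes embeddable.*

No splitting, residual property or curvature condition is assumed here. Torsion-free one-relator groups satisfy the hypotheses [DL07], and so do all groups that attain the $\ell^2$ upper bound on deficiency (Corollary 5.3). The argument produces unitary matrices rather than permutations, and does not show that these groups are sofic.

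The proof of Theorem 1.2 has two parts. In Section 3 we give a criterion for virtual specialness that needs no hyperbolicity. Its colourings, equivalence relations and gluing equations are taken from Agol's proof of the Virtual Haken Conjecture [Ago13]. Agol uses hyperbolicity to make the two sides of each gluing match. We use the canonical completion instead, in the spirit of the symmetric covers of [HW12]. In Section 4 we apply the criterion to a complex whose vertices are odd sets of particles in a bounded window of $F/N$.

## 2 Preliminaries

See [HW08] for background on cube complexes. We call a cube complex *special* if it admits a local isometry to the Salvetti complex of a right-angled Artin group. A *virtually special cubulated group* is a group acting geometrically on a CAT(0) cube complex, with a finite-index subgroup that acts freely with special quotient. Such groups are residually finite [HW08].

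### 2.1 Labelled complexes

It is convenient to describe local isometries by their edge labels.

**Definition 2.1** ($\Gamma$-complexes). Let $\Gamma$ be a simplicial graph, whose vertices we call *labels*. A *$\Gamma$-complex* $Z$ is a set $Z^0$ together with a partially defined injection $z\mapsto za$ for each label $a$, subject to the following condition.

$(\star)$ If $a,b$ are adjacent, $\epsilon,\delta\in\{\pm1\}$, and $za^\epsilon$ and $zb^\delta$ are defined, then $za^\epsilon b^\delta$ and $zb^\delta a^\epsilon$ are defined and equal.

A label $a$ is *present* at $z$ if $za$ or $za^{-1}$ is defined. An *action* of a group $Q$ on $Z$ consists of actions on $\Gamma$ and $Z^0$ such that $(qz)(qa)$ is defined and equal to $q(za)$ whenever $za$ is defined.

**Remark 2.2.** Join $z$ to $za$ by an edge labelled $a$, and fill in a cube for each set of moves at a vertex with pairwise adjacent labels. Condition $(\star)$ says that this is possible, and that the labelling is a local isometry to the Salvetti complex of the right-angled Artin group $A_\Gamma$. We also write $Z$ for this cube complex, which may be disconnected. A loop in $Z$ is null-homotopic if and only if it spells the identity in $A_\Gamma$.

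The next lemma is the canonical completion of Haglund and Wise for a map to a Salvetti complex.

**Lemma 2.3** (Canonical completion). *If $Z^0$ is finite, then the partial maps of a $\Gamma$-complex $Z$ extend to a right action of $A_\Gamma$ on $Z^0$.*

*Proof.* For each label $a$, the set $Z^0$ is partitioned into $a$-cycles and maximal $a$-paths, possibly of length zero. Call these *$a$-lines*. Extend $a$ to a permutation $\sigma_a$ by sending the last vertex of each maximal path to its first.

Let $b$ be adjacent to $a$. By $(\star)$, each of $b^{\pm1}$ is defined on all of an $a$-line or on none of it, and in the first case maps it isomorphically onto an $a$-line. So each partial map $b^k$ has $\sigma_a$-invariant domain and commutes with $\sigma_a$. Now $z\sigma_b=zb^k$, where $k=1$ if $zb$ is defined, and otherwise $k$ is the least integer for which $zb^k$ is defined. This $k$ is the same for $z$ and $z\sigma_a$, so $\sigma_a$ and $\sigma_b$ commute. $\square$

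### 2.2 Flows

**Notation 2.4.** Let $F$ be free on a non-empty set $S$, let $N\triangleleft F$, and write $w\mapsto\bar w$ for the map to $Q:=F/N$. The Cayley graph has vertex set $Q$ and edge set $E=Q\times S$, where $(q,s)$ runs from $q$ to $q\bar s$. Its group of 1-chains $C_1$ is a free $\mathbb ZQ$-module. A word $w\in F$ defines a path starting at $1$, whose 1-chain we denote by $f(w)$. Thus
$$f(ww')=f(w)+\bar wf(w').\tag{2.1}$$

The following fact underlies the Magnus embedding [Mag39].

**Lemma 2.5.** *We have $f(w)=0$ if and only if $w\in[N,N]$. Moreover, $f$ identifies $N/[N,N]$, as a $\mathbb ZQ$-module, with the module $M<C_1$ of 1-cycles.*

*Proof.* The chain $f(w)$ is a cycle if and only if $w\in N$. The Cayley graph has fundamental group $N$ and first homology $M$, and $f|_N$ is the Hurewicz map. Equivariance follows from (2.1). $\square$

## 3 Equivariant covers

This section is devoted to the following criterion. The group $Q$ in it need not have any non-trivial finite quotients.

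**Theorem 3.1.** *Let $Z$ be a connected, locally finite $\Gamma$-complex with at least one edge. Suppose that $Q$ acts on $Z$, freely on the labels and with finitely many orbits of vertices. Then the group $G$ of all lifts of elements of $Q$ to the universal cover $\widetilde Z$ is a virtually special cubulated group.*

We discard the labels that are nowhere present, and write $\Lambda$ for the set of those that remain. The stabiliser of a vertex acts freely on the finite non-empty set of labels present there, so it is finite. Hence $G$ acts geometrically on $\widetilde Z$.

### 3.1 Colours and names

Call distinct labels *neighbours* if they are present at a common vertex. This defines a graph $\Gamma^*$ on $\Lambda$; we reserve the word *adjacent* for $\Gamma$. Write $B_r(a)$ for the ball of radius $r$ about $a$ in $\Gamma^*$.

The pairs $(z,a)$ with $a$ present at $z$ fall into finitely many orbits, and distinct pairs with the same $a$ lie in distinct orbits. So each label is present at boundedly many vertices, and $\Gamma^*$ has bounded degree. Fix $m\geq\max_a|B_2(a)|$. A *colouring* is a map $c:\Lambda\to\{1,\dots,m\}$ that is injective on every ball $B_1(a)$. The group $Q$ acts on colourings by $(qc)(a)=c(q^{-1}a)$.

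**Lemma 3.2.** *There is a $Q$-invariant probability measure $\mu$ on the set of colourings.*

*Proof.* Give the labels independent uniform times in $[0,1]$. Colour each label $a$ with the least colour not used by an earlier label in $B_2(a)$. The probability that this recursion has depth at least $n$ at $a$ is at most $m^n/n!$, so it almost surely defines a colouring. The rule is equivariant. $\square$

**Definition 3.3** (Equivalence of colourings). Given a colouring $c$ and a label $a$, let $D_c(a)$ be the union of the balls $B_2(b)$, where $b$ ranges over the ends of all paths in $\Gamma^*$ that start at $a$ and along which $c$ strictly decreases. We allow $b=a$. Write $c\sim_ac'$ if $c$ and $c'$ agree on $D_c(a)$.

If $c\sim_ac'$, then $c$ and $c'$ have the same decreasing paths from $a$, so $D_{c'}(a)=D_c(a)$. Hence $\sim_a$ is an equivalence relation. It has finitely many classes because $D_c(a)\subset B_{m+1}(a)$.

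Colours alone do not tell us which labels are adjacent, so we record a little more.

**Definition 3.4** (Names). The *name* of $a$ in a colouring $c$ is
$$\nu(a,c):=\big(c(a),\ \{c(b)\mid b\text{ is a neighbour of }a\text{ and is adjacent to }a\}\big).$$
Let $\Theta$ be the finite simplicial graph on the set of names in which $(i,L)$ is joined to $(i',L')$ when $i\in L'$ and $i'\in L$.

**Lemma 3.5.** *Let $a,b$ be neighbours and let $c$ be a colouring.*

1. *The names $\nu(a,c)$ and $\nu(b,c)$ are distinct. They are joined in $\Theta$ if and only if $a$ and $b$ are adjacent.*
2. *If $c\sim_bc'$, then $\nu(a,c)=\nu(a,c')$ and $\nu(b,c)=\nu(b,c')$.*
3. *If $c\sim_bc'$ and $c(a)<c(b)$, then $c\sim_ac'$.*

*Proof.* For (1), note that $c(a)\neq c(b)$, that $b$ is the only neighbour of $a$ with colour $c(b)$, and vice versa. Both names in (2) depend only on the colours in $B_2(b)$. In (3) we have $D_c(a)\subset D_c(b)$. $\square$

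### 3.2 Partial covers

We will build a cover of $Z$ by starting with its vertices and adding the edges one colour at a time.

**Definition 3.6** ($j$-covers). Let $0\leq j\leq m$. A *$j$-cover* is a non-empty $\Gamma$-complex $V$ on which $Q$ acts, by the given action on labels, and freely and with finitely many orbits on $V^0$. It comes with an equivariant map $\phi:V^0\to Z^0$ and an equivariant choice of colouring $c_v$ for each $v\in V^0$, such that:

1. $va^\epsilon$ is defined if and only if $\phi(v)a^\epsilon$ is defined and $c_v(a)>j$. In that case $\phi(va^\epsilon)=\phi(v)a^\epsilon$ and $c_{va^\epsilon}\sim_ac_v$.
2. Whenever $za$ is defined and $\kappa$ is a class of $\sim_a$,
$$\#\{v\in\phi^{-1}(z)\mid c_v\in\kappa\}=\#\{v\in\phi^{-1}(za)\mid c_v\in\kappa\}.$$

The fibres of $\phi$ are finite because the vertex stabilisers of $Z$ are.

**Lemma 3.7.** *There is an $m$-cover.*

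*Proof.* For $z\in Z^0$, let $\sim_z$ be the common refinement of the relations $\sim_a$ with $a$ present at $z$. Consider the pairs $(z,\lambda)$ with $\lambda$ a class of $\sim_z$. They fall into finitely many orbits. An element fixing $(z,\lambda)$ permutes the labels present at $z$ and preserves their colours, so it fixes each of them. Hence $Q$ acts freely on these pairs.

We look for a $Q$-invariant function $\omega\geq0$ on the pairs such that
$$\sum_{\lambda\subset\kappa}\omega(z,\lambda)=\sum_{\lambda\subset\kappa}\omega(za,\lambda)$$
for all $z,a,\kappa$ as in Definition 3.6(2). Modulo $Q$, this is a finite homogeneous linear system with integer coefficients. It has the non-zero non-negative solution $\omega(z,\lambda)=\mu(\lambda)$, for which both sides equal $\mu(\kappa)$. So it has such a solution in integers.

Let $V^0$ consist of $\omega(z,\lambda)$ copies of each pair $(z,\lambda)$. For a copy $v$ of $(z,\lambda)$, put $\phi(v)=z$ and choose $c_v\in\lambda$ equivariantly. No edges are required. $\square$

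**Lemma 3.8.** *Let $V$ be a $j$-cover. Then the rule*
$$[v]\,\nu(a,c_v)^\epsilon:=[va^\epsilon]$$
*makes $V^0/Q$ the vertex set of a finite $\Theta$-complex $\overline V$, and $V\to\overline V$ is a covering of cube complexes.*

*Proof.* Names are $Q$-invariant, and the labels present at $\phi(v)$ have distinct names in $c_v$, so the rule is well defined. By Lemma 3.5(2), an edge has the same name at its two ends, so the partial maps for $\epsilon=\pm1$ are mutually inverse. By Lemma 3.5(1), two moves at $v$ have adjacent labels exactly when their names are joined in $\Theta$. In that case they span a square in $V$, whose opposite edges have equal names by Lemma 3.5(2). This proves $(\star)$ for $\overline V$, and shows that $V\to\overline V$ is an isomorphism on links. $\square$

The key step is the following.

**Lemma 3.9** (Gluing). *If there is a $j$-cover with $j\geq1$, then there is a $(j-1)$-cover.*

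*Proof.* Let $V$ be a $j$-cover. Applying Lemma 2.3 to $\overline V$ gives a homomorphism $\theta$ from $A_\Theta$ to a finite group $H$ of permutations of $V^0/Q$. Define $V'$ on the set $V^0\times H$ by
$$(v,h)a^\epsilon:=\big(va^\epsilon,\ h\,\theta(\nu(a,c_v))^\epsilon\big).$$
The map $\phi$, the colourings and the action of $Q$ are taken from the first factor. Then $V'$ is a $\Gamma$-complex by Lemma 3.5(1) and (2), and it is again a $j$-cover.

Fix a label $a$ and a class $\kappa$ of $\sim_a$ whose colourings give $a$ the colour $j$. The colour and the name of each neighbour $b$ of $a$ depend only on $\kappa$; write $\nu(b,\kappa)$ for the name. Let $B$ be the set of neighbours of $a$ that are adjacent to $a$ and have colour greater than $j$. Put
$$\begin{aligned}
Y&:=\{z\in Z^0\mid za\text{ is defined}\},\\
U^-&:=\{u\in V^0\times H\mid\phi(u)\in Y,\ c_u\in\kappa\},\\
U^+&:=\{u\in V^0\times H\mid\phi(u)\in Ya,\ c_u\in\kappa\}.
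\end{aligned}$$
By $(\star)$, the sets $Y$ and $Ya$ are closed under moves with labels in $B$, and $z\mapsto za$ is an isomorphism of the resulting labelled graphs. By Lemma 3.5(3), the sets $U^\pm$ are also closed under these moves. Definition 3.6(1) now shows that $u\mapsto\phi(u)$ and $u\mapsto\phi(u)a^{-1}$ are finite coverings of labelled graphs $U^-\to Y$ and $U^+\to Y$, possibly with some empty fibres.

*Claim.* These two coverings are isomorphic.

*Proof of claim.* Let $\gamma$ be a loop in $Y$ that spells $b_1^{\delta_1}\cdots b_k^{\delta_k}$, and put
$$h_\gamma:=\theta(\nu(b_1,\kappa))^{\delta_1}\cdots\theta(\nu(b_k,\kappa))^{\delta_k}\in H.$$
A lift of $\gamma$ to either covering that starts at $(v,h)$ ends at $(v',hh_\gamma)$, where $\phi(v')=\phi(v)$ and $[v']=[v]h_\gamma$.

Suppose $h_\gamma=1$. Then $v'=qv$ for some $q\in Q$. Both $a$ and $q^{-1}a$ are present at $\phi(v)$, and
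$$c_v(q^{-1}a)=c_{v'}(a)=j=c_v(a).$$
Hence $q^{-1}a=a$, and so $q=1$.

Thus a lift of $\gamma$ closes up if and only if $h_\gamma=1$, wherever it starts. Over a given component of $Y$, all components of $U^-$ and $U^+$ are therefore copies of one regular cover. The numbers of copies agree by Definition 3.6(2). $\blacksquare$

Choose an isomorphism of coverings $\alpha:U^-\to U^+$, and set $ua:=\alpha(u)$ for $u\in U^-$. Do this for one label $a$ in each orbit and for all its classes $\kappa$ of colour $j$. Then extend equivariantly, which is possible because $Q$ acts freely on $\Lambda$. The old $a$-edges join vertices where $a$ has colour greater than $j$, so $a$ is still a partial injection. Conditions (1) and (2) of Definition 3.6 now hold for $j-1$.

It remains to check $(\star)$ for two moves at a vertex $u$ with adjacent labels $a,b$. These labels have different colours in $c_u$. If both colours exceed $j$, then the required square was already in $V'$. Otherwise we may assume that $c_u(a)=j<c_u(b)$. Then $b$ lies in the corresponding set $B$, and the square exists because $\alpha$ is an isomorphism of labelled graphs. $\square$

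### 3.3 Proof of Theorem 3.1

Lemmas 3.7 and 3.9 provide a $0$-cover $V$. By Definition 3.6(1), $\phi:V\to Z$ is a finite-sheeted covering of cube complexes. Let $V_0$ be a component of $V$, and identify its universal cover with $\widetilde Z$. The lifts of the elements of $Q$ that stabilise $V_0$ form a subgroup $G_0<G$. By Lemma 3.8, $G_0$ acts freely on $\widetilde Z$ with quotient a component of $\overline V$. This quotient is finite and special. Since $G$ acts properly and $G_0$ acts cocompactly, $G_0$ has finite index in $G$. $\square$

## 4 Particle complexes

We return to Notation 2.4 with $S$ finite, and give $Q$ the word metric. Fix $R\geq1$.

### 4.1 The construction

The complex below is a state complex of the kind studied by Ghrist and Peterson [GP07]. That pairs of particles should compute first homology is an idea borrowed from the Dold–Thom theorem.

**Construction 4.1** (Particles in a window). A *state* is a pair $(\Delta,\beta)$ with $\beta\subset\Delta\subset Q$, where $\Delta$ has diameter at most $R$ and $|\beta|$ is odd. We call $\Delta$ the *window* and the points of $\beta$ the *particles*. There are two kinds of move.

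- For $p\in Q$, the move $t_p$ adds $p$ to the window. It is defined if $p\notin\Delta$ and $\Delta\cup\{p\}$ has diameter at most $R$. Thus $t_p^{-1}$ is defined if and only if $p\in\Delta-\beta$.
- For $e\in E$, the move $x_e$ adds $\partial e$ to $\beta$ modulo 2. Both $x_e$ and $x_e^{-1}$ are defined if and only if the endpoints of $e$ lie in $\Delta$.

The *support* of $t_p$ is $\{p\}$, and the support of $x_e$ is the set of endpoints of $e$. Let $\Gamma$ be the graph on these labels in which distinct labels are adjacent if the union of their supports has diameter at most $R$, with one exception: $t_p$ is not adjacent to $x_e$ when $p$ is an endpoint of $e$.

**Lemma 4.2.** *The states form a locally finite $\Gamma$-complex. The group $Q$ acts on it by translation, freely on the labels and with finitely many orbits of vertices.*

*Proof.* We check $(\star)$ in three cases. Two moves $x_e^\epsilon,x_{e'}^\delta$ leave the window unchanged and commute. If $p$ is not an endpoint of $e$, then neither of $t_p^\epsilon,x_e^\delta$ affects whether the other is defined, and they commute. Finally, let $t_p,t_{p'}$ be adjacent, with $t_p^\epsilon$ and $t_{p'}^\delta$ both defined at some state. The set obtained by making both changes to the window contains $\beta$. Any pair of its points either equals $\{p,p'\}$ or lies in one of the two intermediate windows, so it has diameter at most $R$.

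Since $|\beta|$ is odd, the window is never empty. So only finitely many labels are present at each state, and each state has a translate whose window lies in the $R$-ball about $1$. The action on labels is free because $Q$ acts freely on $Q$ and on $E$. $\square$

For $q\in Q$ let $z_q:=(\{q\},\{q\})$. For an edge $e$ from $q$ to $q'$, put
$$y_e:=\begin{cases}t_{q'}\,x_e\,t_q^{-1}&\text{if }q\neq q',\\ x_e&\text{if }q=q'.\end{cases}$$
This word spells a path from $z_q$ to $z_{q'}$. Hence the component $Z$ that contains $z_1$ is $Q$-invariant, and it satisfies the hypotheses of Theorem 3.1. By Remark 2.2, the group of lifts is
$$G=\{(g,q)\in A_\Gamma\rtimes Q\mid g\text{ is spelled by a path in }Z\text{ from }z_1\text{ to }z_q\}.$$

### 4.2 Proof of Theorem 1.2

The group $G$ is a virtually special cubulated group by Theorem 3.1. Define $\psi:F\to G$ by $\psi(s):=(y_{(1,s)},\bar s)$ for $s\in S$. If the path of $w\in F$ is $e_1^{\epsilon_1}\cdots e_k^{\epsilon_k}$, then
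$$\psi(w)=(y_{e_1}^{\epsilon_1}\cdots y_{e_k}^{\epsilon_k},\ \bar w).$$

The homomorphism $A_\Gamma\to C_1$ given by $t_p\mapsto0$ and $x_e\mapsto e$ takes the first coordinate of $\psi(w)$ to $f(w)$. So property (1) follows from Lemma 2.5.

Now suppose that $w$ has length at most $R$, and let $P$ be the vertex set of its path. As $P$ has diameter at most $R$, the $t_p$ with $p\in P$ commute. For $q\in P$ put
$$T_q:=\prod_{p\in P-\{q\}}t_p.$$
If $e$ runs from $q\in P$ to $q'\in P$, then $x_e$ commutes with $t_p$ for all $p\in P-\{q,q'\}$, so $y_e=T_qx_eT_{q'}^{-1}$. Therefore
$$y_{e_1}^{\epsilon_1}\cdots y_{e_k}^{\epsilon_k}=T_1\,x_{e_1}^{\epsilon_1}\cdots x_{e_k}^{\epsilon_k}\,T_{\bar w}^{-1}.\tag{4.1}$$
The $x_{e_i}$ also commute with each other. If $w\in[N,N]$, then $\bar w=1$ and $f(w)=0$, so the right-hand side of (4.1) is trivial. This proves property (2).

Finally, $G$ is residually finite, so it has a finite quotient in which every non-trivial $\psi(w)$ with $|w|\leq R$ survives. Composing with $\psi$ gives the homomorphism required by Definition 1.1. $\square$

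**Remark 4.3.** The group $F/[N,N]$ is also LEF when $S$ is infinite. Indeed, if $F_0$ is generated by a finite subset of $S$ and $N_0=N\cap F_0$, then $F_0\cap[N,N]=[N_0,N_0]$ by Lemma 2.5.

### 4.3 Proof of Theorem 1.4

Regard the path of $w\in F$ as an element $\tilde w$ of the free group $F(E)$. The map $w\mapsto\tilde w$ embeds $N$ as a retract of $F(E)$, where the retraction collapses a spanning tree. Moreover $\mathfrak U(F(E))<[F(E),F(E)]$, so $\tilde w\in\mathfrak U(F(E))$ implies $f(w)=0$ and hence $w\in N$. It follows that
$$w\in\mathfrak U(N)\iff\tilde w\in\mathfrak U(F(E)).\tag{4.2}$$

Let $V$ be a $0$-cover of $Z$. Its vertices over the states $z_q$ form a finite set $\Omega$ of $Q$-orbits. The group $F$ acts on $\Omega$, through $\psi$, by lifting the paths $y_{e_1}^{\epsilon_1}\cdots y_{e_k}^{\epsilon_k}$. Reading the colours of the $x$-edges of such a lift, with signs, gives a word in the letters $1,\dots,m$. Let $L$ be the relatively free group of $\mathfrak U$ on these letters. Colours of edges are $Q$-invariant, so we obtain a homomorphism
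$$\chi:F\to L^\Omega\rtimes\operatorname{Sym}(\Omega).$$

Let $|w|\leq R$, define $P$ and $T_q$ as above, and consider the lift that starts at $v\in\phi^{-1}(z_1)$. The squares that give (4.1) lift to $V$. They show that each $x$-edge of this lift is parallel to the corresponding edge of the path from $vT_1$ that spells $x_{e_1}^{\epsilon_1}\cdots x_{e_k}^{\epsilon_k}$. Along the latter path the window is $P$, so all the labels $x_{e_i}$ are present throughout. By Lemma 3.5(2), the colour read for $x_{e_i}$ is therefore $c_{vT_1}(x_{e_i})$, and distinct edges of the Cayley graph receive distinct colours.

So the word we read is $\tilde w$ with its letters renamed injectively. By (4.2), it is trivial in $L$ if and only if $w\in\mathfrak U(N)$. In that case $w\in[N,N]$, so $\psi(w)=1$ and $w$ also acts trivially on $\Omega$. Hence $\chi$ kills exactly those words of length at most $R$ that lie in $\mathfrak U(N)$. The target of $\chi$ is LEF because $L$ is LEF and $\Omega$ is finite, and the theorem follows. $\square$

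## 5 Hyperlinear groups

Write $\mathcal N(H)$ for the von Neumann algebra of a countable group $H$, with canonical unitaries $u_h$, trace $\tau$ and norm $\|x\|_2=\tau(x^*x)^{1/2}$. A countable group $F/N$ is *hyperlinear* if the indicator function of $N$ is a pointwise limit of normalised traces of finite-dimensional unitary representations of $F$. We use the standard fact that $H$ is hyperlinear if and only if $\mathcal N(H)$ embeds, preserving the trace, in a tracial ultraproduct of matrix algebras (see [Pes08]). Unitaries in such an ultraproduct lift to sequences of unitary matrices. So in that case $\tau\circ\pi$ is a limit of the above kind for every homomorphism $\pi$ from $F$ to the unitary group of $\mathcal N(H)$.

Let $Q$ be as in Theorem 1.5, and use Notation 2.4 with $S$ countable. Put $\widehat Q:=F/[N,N]$. This group is hyperlinear by Theorem 1.2 and Remark 4.3. As $Q$ has cohomological dimension at most two, it is torsion-free, and the module $M$ in the exact sequence
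$$0\to M\to C_1\to\mathbb ZQ\to\mathbb Z\to0$$
is projective.

### 5.1 Logarithms

By Lemma 2.5 we may view $M$ as an abelian normal subgroup of $\widehat Q$. Then $Q$ acts by conjugation on the abelian algebra $\mathcal N(M)\subset\mathcal N(\widehat Q)$. Let $\mathcal H_0$ be the real vector space of self-adjoint elements of $\mathcal N(M)$ with trace zero, and let $\mathcal H\subset\ell^2(M-\{0\})$ be its completion.

**Lemma 5.1.** *There is a $\mathbb ZQ$-homomorphism $\Psi:M\to\mathcal H_0$ with $e^{i\Psi(r)}=u_r$ for all $r\in M$.*

*Proof.* The map $x\mapsto e^{ix}$ is a $\mathbb ZQ$-homomorphism from $\mathcal H_0$ to the unitary group of $\mathcal N(M)$. A non-zero $r\in M$ has infinite order, so the spectral measure of $u_r$ is uniform on the circle, and the principal argument of $u_r$ has trace zero. Thus the image of this homomorphism contains every $u_r$. Since $M$ is projective, the map $r\mapsto u_r$ lifts to $\mathcal H_0$. $\square$

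**Lemma 5.2** (Approximate extension). *Given $r_1,\dots,r_k\in M$ and $\varepsilon>0$, there is a $\mathbb ZQ$-homomorphism $\Phi:C_1\to\mathcal H_0$ with $\|\Phi(r_l)-\Psi(r_l)\|_2<\varepsilon$ for all $l$.*

*Proof.* Make $\mathcal H$ a right module by $\xi q:=q^{-1}\xi$. All tensor products below are over $\mathbb ZQ$.

*Claim.* The map $\mathcal H\otimes M\to\mathcal H\otimes C_1$ is injective.

*Proof of claim.* Suppose that $\zeta\neq0$ lies in the kernel. As $M$ is a summand of a free module, we can regard $\zeta$ as a finitely supported tuple of vectors in $\mathcal H$. The group $Q$ is torsion-free and chains have finite support, so $Q$ acts freely on $M-\{0\}$. Restricting to a suitable orbit gives an equivariant map $\mathcal H\to\ell^2(Q)$ that does not kill $\zeta$. Multiplying on the left by a suitable projection in $\mathcal N(Q)$ of trace close to 1, we obtain a non-zero tuple with entries in $\mathcal N(Q)$. This tuple lies in
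$$\ker\big(\mathcal N(Q)\otimes M\to\mathcal N(Q)\otimes C_1\big)=H_2(Q;\mathcal N(Q)).$$
A non-zero submodule of a projective $\mathcal N(Q)$-module has positive dimension [Lüc02, Chapter 6]. This contradicts $b_2^{(2)}(Q)=0$. $\blacksquare$

As $\Phi$ varies, the tuples $(\Phi(r_l))_l$ form a linear subspace of $\mathcal H^k$. It suffices to show that any $(\xi_l)_l$ orthogonal to this subspace is orthogonal to $(\Psi(r_l))_l$. Put $\zeta:=\sum_l\xi_l\otimes r_l\in\mathcal H\otimes M$, and write its image in $\mathcal H\otimes C_1$ as a finite sum $\sum_s\eta_s\otimes(1,s)$. For every $\Phi$ we have
$$\sum_s\langle\eta_s,\Phi(1,s)\rangle=\sum_l\langle\xi_l,\Phi(r_l)\rangle=0.$$
The values $\Phi(1,s)\in\mathcal H_0$ are arbitrary, so every $\eta_s$ vanishes. The claim gives $\zeta=0$, and therefore $\sum_l\langle\xi_l,\Psi(r_l)\rangle=0$. $\square$

### 5.2 Proof of Theorem 1.5

Let $W\subset N$ be finite and let $\varepsilon>0$. Choose $\Phi$ by applying Lemma 5.2 to the cycles $f(w)$ with $w\in W$. For $w\in F$ define
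$$\pi(w):=e^{-i\Phi(f(w))}\,u_w\in\mathcal N(\widehat Q).$$
Conjugation by $u_w$ acts on $\mathcal N(M)$ as $\bar w$, so (2.1) shows that $\pi$ is a homomorphism to the unitary group.

If $w\notin N$, then $\pi(w)$ is supported on a non-trivial coset of $M$, so $\tau(\pi(w))=0$. If $w\in W$, then $u_w=e^{i\Psi(f(w))}$, so
$$|\tau(\pi(w))-1|\leq\|\Psi(f(w))-\Phi(f(w))\|_2<\varepsilon.$$
Hence the indicator function of $N$ is a pointwise limit of functions $\tau\circ\pi$. As $\widehat Q$ is hyperlinear, each of these is a pointwise limit of normalised traces of finite-dimensional unitary representations. Therefore $Q$ is hyperlinear. $\square$

**Corollary 5.3.** *If $Q$ has a finite presentation of deficiency $1+b_1^{(2)}(Q)$, then $Q$ is hyperlinear. In particular, this holds for every group of deficiency one with vanishing first $\ell^2$-Betti number.*

*Proof.* The deficiency is positive, so $Q$ is infinite. The presentation complex $X$ has Euler characteristic $-b_1^{(2)}(Q)$, so $b_2^{(2)}(\widetilde X)=0$ by the $\ell^2$ Euler–Poincaré formula [Lüc02, Theorem 1.35]. Thus $\widetilde X$ has no non-zero square-summable 2-cycles, and in particular $X$ is aspherical. Now apply Theorem 1.5. $\square$
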